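# Capillary minimal annuli in Euclidean and hyperbolic balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every embedded free boundary minimal annulus in a geodesic ball of $\mathbb H^3$ is rotational, as conjectured by Medvedev. We classify the embedded capillary minimal annuli in the Euclidean ball, for all contact angles, and prove an embeddedness conjecture of Fernández, Hauswirth and Mira. We also show that every *immersed* capillary minimal annulus in such a ball has a reflection symmetry and spectral genus at most two. The proofs rest on an oscillation theorem for the double-row transfer matrix.

## 1. Introduction

Let $B$ be a geodesic ball in $\mathbb R^3$ (curvature $c=0$) or $\mathbb H^3$ ($c=-1$), with outer unit normal $\mathbf n$. A *capillary minimal annulus* is a smooth minimal immersion $X:\Sigma\to\overline B$ of a compact annulus, with unit normal $N$, such that $X(\partial\Sigma)\subset\partial B$ and $\langle N,\mathbf n\rangle$ is constant on $\partial\Sigma$. It has *free boundary* if this constant is $0$.

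### Previous results

- The critical catenoid conjecture [N, FL] says that an embedded free boundary minimal annulus in the Euclidean ball is rotational. It was proved in 2026 by Parise–Zhu [PZ] and Chodosh–Gianocca [CG], through the Steklov characterization of Fraser–Schoen [FS]. Parise and Zhu also treat spherical caps. Souam [So] showed that in $\mathbb R^3$ it suffices for each boundary curve to be embedded.
- Medvedev [M] conjectured the same statement in $\mathbb H^3$. The best result I know is due to C. Lima [L], who assumes antipodal symmetry. Cerezo [Ce] constructed non-rotational immersed examples, and left the conjecture open even for annuli foliated by spherical curvature lines.
- For other contact angles, rotational symmetry fails. Fernández–Hauswirth–Mira [FHM] constructed capillary minimal annuli $\mathbb A_n(\mu)$, $n\ge2$, $\mu\ge0$, in the Euclidean ball, some of which are embedded and non-rotational. They conjectured that all of them are embedded. They also asked whether every embedded example with prismatic symmetry is one of them.
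- Kilian–Smith [KS] used Sklyanin's $K$-matrices to show that free boundary annuli of nonzero constant mean curvature have finite type. They do not treat the minimal case.

### New results

**Theorem A.** *Every immersed capillary minimal annulus in $B$ is invariant under a reflection in a totally geodesic plane through the centre of $B$. The reflection exchanges the boundary components and fixes a closed curve of positive curvature, which we call the waist. The spectral genus (defined in §5) is at most $2$.*

Orient $N$ so that the waist curves towards $N$. If $X$ is an embedding, the waist is simple.

**Theorem B.** *Suppose the waist is simple. Then either the annulus is rotational, or all of the following hold:*

1. *$\langle N,\mathbf n\rangle<0$;*
2. *the annulus is foliated by spherical curvature lines;*
3. *it has prismatic symmetry $D_n\times\mathbb Z_2$ for some $n\ge2$.*

*In particular, every embedded free boundary minimal annulus in a geodesic ball of $\mathbb H^3$ is rotational.*

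For a plane curve of curvature $\kappa>0$ and arclength $\ell$, write $\kappa=e^{-2\omega}$ and $d\theta=\sqrt\kappa\,d\ell$.

**Theorem C.** *A capillary minimal annulus in the Euclidean unit ball is embedded if and only if its waist is simple. Taking the waist is a bijection from congruence classes of non-rotational embedded examples to similarity classes of non-circular simple closed plane curves with $\kappa>0$ that satisfy*
$$\omega_\theta^2=-e^{-2\omega}-2a_1e^{\omega}+2b_1e^{-\omega}+\gamma \tag{1}$$
*for some constants $a_1>0$, $b_1$, $\gamma$.*

The annuli $\mathbb A_n(\mu)$ are those built on closed convex solutions of (1). So Theorem C proves the conjecture of [FHM], and answers their question with no symmetry hypothesis. Theorem B also gives an independent proof of the Euclidean critical catenoid conjecture.

### Method

The idea comes from Avan–Caudrelier–Crampé [ACC], who build on Sklyanin [Sk]. An integrable boundary condition is a zero curvature equation for a matrix $K_\pm$. Transporting both matrices to an interior point gives the double-row transfer matrix and the generating function of the Lax matrices.

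We show that, when $c\le0$, the two transported matrices are proportional at so many real values of the spectral parameter that, after division by these zeros, only a cubic polynomial remains.

## 2. The linear system and its boundary solutions

Let $r$ be the distance to the centre of $B$, let $r_0$ be the radius, and let $\nu$ be the outer conormal of $\Sigma$. The function $r^2$ (respectively $\cosh r$) is strictly subharmonic on $\Sigma$. So the interior lies in the open ball and $\langle\nu,\mathbf n\rangle>0$.

The boundary curves are curvature lines by Joachimsthal's theorem. Hence the Hopf differential is a real constant in the flat coordinate of the conformal cylinder. It is nonzero, since otherwise the open annulus would cover a totally geodesic disc. After rescaling the coordinates and choosing the sign of $N$,
$$\Sigma=[-T,T]\times\mathbb R/P\mathbb Z,\qquad \mathrm I=e^{2\omega}(ds^2+d\theta^2),\qquad \mathrm{II}=d\theta^2-ds^2 .$$

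Put $e_1=e^{-\omega}X_s$ and $e_2=e^{-\omega}X_\theta$. Write $\mathbf n=(\nu+\beta N)/\sqrt{1+\beta^2}$ and $\alpha=\kappa_0\sqrt{1+\beta^2}$, where $\kappa_0=1/r_0$ or $\coth r_0$. The Gauss equation, and differentiation of $\mathbf n$ along the boundary, give
$$\omega_{ss}+\omega_{\theta\theta}=e^{-2\omega}-ce^{2\omega},\qquad \pm\omega_s=\alpha e^\omega+\beta e^{-\omega}\ \text{ at } s=\pm T. \tag{2}$$
Here $\alpha>0$ and $\alpha^2+c>0$. The function $\omega$ is analytic in the interior, so it is determined by its Cauchy data on $s=0$.

For $H\in\mathbb C$, consider the following system for $v=(f,\varphi,\tau_1,\tau_2)$ on the strip $[-T,T]\times\mathbb R$:
$$\begin{aligned}
&f_s=e^\omega\tau_1,\qquad \varphi_s=e^{-\omega}\tau_1,\qquad (\tau_2)_s=\omega_\theta\tau_1,\\
&(\tau_1)_s=-\omega_\theta\tau_2+e^\omega(H\varphi-cf)-e^{-\omega}(\varphi-Hf),\\
&f_\theta=e^\omega\tau_2,\qquad \varphi_\theta=-e^{-\omega}\tau_2,\qquad (\tau_1)_\theta=\omega_s\tau_2,\\
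&(\tau_2)_\theta=-\omega_s\tau_1+e^\omega(H\varphi-cf)+e^{-\omega}(\varphi-Hf).
\end{aligned}\tag{3}$$
These are the frame equations of the Lawson cousin of $X$ with mean curvature $H$. Cross-differentiation shows that the compatibility condition is the Gauss equation. The quadratic form
$$Q(v)=\tau_1^2+\tau_2^2+\varphi^2-2H\varphi f+cf^2=\tau_1^2+\tau_2^2+(\varphi-Hf)^2-(H^2-c)f^2$$
is constant on each solution. We write $\langle\cdot,\cdot\rangle$ also for its polarization.

By the boundary condition in (2), the constant vector
$$\big(\alpha-\beta H,\ \alpha H-\beta c,\ \pm(H^2-c),\ 0\big) \tag{4}$$
solves the $\theta$-equations along $s=\pm T$. It therefore extends to a solution $k_\pm(H)$ that is $P$-periodic in $\theta$ and entire in $H$. For any solution $v$,
$$\langle v,k_\pm\rangle=(H^2-c)\,(\pm\tau_1+\beta\varphi-\alpha f)\big|_{s=\pm T}. \tag{5}$$
In particular,
$$Q(k_\pm)=-(H^2-c)D(H),\qquad D(H)=\alpha^2+c(1+\beta^2)-2\alpha\beta H-H^2 .$$
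We note that
$$D(0)>0,\qquad D(\beta c/\alpha)=(\alpha^2+c)(1-c\beta^2/\alpha^2)>0. \tag{6}$$

*Relation to [ACC].* Let $\lambda_{1,2}=H\pm\delta$ with $\delta^2=H^2-c$. System (3) is the tensor product of the usual $2\times2$ Lax pairs at $\lambda_1$ and $\lambda_2$. The vectors (4) correspond to
$$K_\pm=\begin{pmatrix}\alpha-\beta\lambda_2&\mp\delta\\ \mp\delta&\alpha-\beta\lambda_1\end{pmatrix}.$$
Their constancy along the boundary is the boundary zero curvature equation, and $\langle k_+,k_-\rangle$ is a multiple of the double-row transfer matrix. The proofs use only the form (3).

**Lemma 1.** *The solution $m=(k_+-k_-)/(2(H^2-c))$ is entire in $H$, and $m(0)=0$. Moreover,*
$$k_\pm\equiv(\alpha-\beta H)(1,H,0,0)\pmod{H^2-c}.$$

*Proof.* Write $k_\pm=(\alpha-\beta H)(1,H,0,0)+(H^2-c)w_\pm$. Then $w_\pm$ solves (3) with $H\varphi-cf$ replaced by $H\varphi-cf+\alpha-\beta H$, and equals $(0,\beta,\pm1,0)$ at $s=\pm T$. So $w_\pm$ is entire.

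Let $u=\alpha(r^2-r_0^2)/2$ if $c=0$, and $u=\alpha(\cosh r/\cosh r_0-1)$ if $c=-1$. The ambient Hessian of $u$ is $\alpha-cu$ times the metric. On $\partial\Sigma$ we have $u=0$ and $\nabla u=\nu+\beta N$. By the Gauss–Weingarten equations,
$$w_+(0)=w_-(0)=\big(u,\langle\nabla u,N\rangle,\langle\nabla u,e_1\rangle,\langle\nabla u,e_2\rangle\big). \tag{7}$$
Hence $m=(w_+-w_-)/2$ vanishes at $H=0$. ∎

For large $H$ put $H=-\sigma^2/2$, and replace $f,\varphi$ by
$$x=\tfrac\sigma2(e^\omega\varphi+e^{-\omega}f),\qquad y=\tfrac\sigma2(e^\omega\varphi-e^{-\omega}f).$$
Up to coefficients of size $O(1/\sigma)$, system (3) becomes
$$\begin{aligned}
x_s&=\sigma\tau_1+\omega_sy,&(\tau_1)_s&=-\sigma x-\omega_\theta\tau_2,&y_s&=\omega_sx,&(\tau_2)_s&=\omega_\theta\tau_1,\\
y_\theta&=-\sigma\tau_2+\omega_\theta x,&(\tau_2)_\theta&=-\sigma y-\omega_s\tau_1,&x_\theta&=\omega_\theta y,&(\tau_1)_\theta&=\omega_s\tau_2 .
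\end{aligned}$$

**Lemma 2.** *In these variables the following hold, uniformly in the base point.*

*(a) Transport by $t$ in the $s$-direction equals the transport of the system $x_s=\sigma\tau_1$, $(\tau_1)_s=-\sigma x$, $y_s=(\tau_2)_s=0$, up to an error $O(e^{|t\operatorname{Im}\sigma|}/|\sigma|)$.*

*(b) As $\sigma\to+\infty$, every periodic solution satisfies $|y|+|\tau_2|\le C\sigma^{-1}(|x|+|\tau_1|)$.*

*Proof.* In either direction the coefficient matrix is $\sigma\Lambda+A+O(1/\sigma)$. Here $\Lambda$ is constant and diagonalizable, and $A$ exchanges the kernel and range of $\Lambda$. So $A=[\Lambda,Y]$ for a smooth $Y$. The substitution $v=(I-Y/\sigma)\tilde v$ removes $A$, and Gronwall's inequality gives (a).

In the same way, transport by $\pm P$ in the $\theta$-direction is $e^{\pm\sigma P\Lambda}+O(e^{\sigma P}/\sigma)$. A periodic solution is fixed by both transports. Projecting on the expanding direction of each gives (b). ∎

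## 3. The oscillation theorem

**Proposition 3.** *There are distinct negative numbers $H_j=-\sigma_j^2/2$, for $j=2,3,\dots$, such that*
$$k_+(H_j)=(-1)^jk_-(H_j),\qquad \sigma_j=\frac{(j+1)\pi}{2T}+O(1/j).$$

The essential point is that the sequence starts at $j=2$, for every annulus.

*Proof.* For real $H<0$, the form $Q$ is Lorentzian on the four-dimensional space of real solutions. A nonzero solution with $Q\le0$ has nowhere vanishing $f$. Call it *positive* if $f>0$.

**Step 1: a family of planes.** As $\sigma\to+\infty$, the vector $k_\pm/(H^2-c)$ at $s=\pm T$ is
$$(x,\tau_1,y,\tau_2)=(0,\pm1,0,0)+O(1/\sigma). \tag{8}$$
By Lemma 2(a), the analytic function $k_-\wedge k_+$ is not identically zero. Dividing out its zeros gives a continuous family of planes $\Pi_H$, $H<0$. Each contains $k_\pm$ and consists of periodic solutions.

We have $Q=x^2+\tau_1^2+\tau_2^2-y^2+O(\sigma^{-2})$. By Lemma 2(b), for large $\sigma$ the plane $\Pi_H$ is $O(1/\sigma)$-close to the $(x,\tau_1)$-plane at every point. So it is spacelike.

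Let $(-\infty,E_*)$ be the maximal initial interval on which $\Pi_H$ is spacelike. Since $k_\pm$ is timelike where $D>0$, (6) gives $E_*<\min(0,\beta c/\alpha)$. The plane $\Pi_{E_*}$ is degenerate, and its null line is also the unique null line of $\Pi_{E_*}^\perp$.

**Step 2: for $H\le E_*$, every positive null vector in $\Pi_H^\perp$ has $\varphi<0$ on the whole strip.**

For large $\sigma$, such a vector is at each point a positive multiple of $(x,\tau_1,y,\tau_2)=(0,0,-1,\pm1)+O(1/\sigma)$. So the claim holds there.

The set of these vectors is invariant under $\theta\mapsto\theta+P$. By compactness, if the claim fails then it fails at a least value $H_0\le E_*$, for some vector $v$. This $v$ is a limit of positive null vectors $v_H\in\Pi_H^\perp$ as $H\uparrow H_0$. Hence $\varphi_v\le0$ everywhere, and $\varphi_v(p)=0$ at some point $p$.

Suppose $p$ is a boundary point. Then (5) gives $\pm\tau_1=\alpha f$ at $p$. So $Q(v)\ge(\alpha^2+c)f(p)^2>0$, a contradiction.

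Suppose $p$ is interior. Then $d\varphi(p)=0$, so $\tau_1=\tau_2=0$ at $p$, and $0=Q(v)=cf(p)^2$. This is a contradiction if $c=-1$.

If $c=0$, then (3) gives $f_{ss}=-f_{\theta\theta}=H_0f\ne0$ and $f_{s\theta}=0$ at $p$. Thus $p$ is a nondegenerate critical point of $f$, and the first component of $v_H$ has a critical point $p_H\to p$. At $p_H$ we have $0=Q(v_H)=\varphi(\varphi-2Hf)$. The second factor is nonzero for $H$ near $H_0$. So $\varphi_{v_H}(p_H)=0$, contradicting the minimality of $H_0$.

**Step 3: a Prüfer angle.** For $H<E_*$ define $G(p)\in\Pi_H$ by
$$\langle G(p),v\rangle=-\varphi_v(p)\qquad\text{for all } v\in\Pi_H.$$
We claim that $G(p)\ne0$. Choose a nonzero $v'\in\Pi_H^\perp$ with $\varphi_{v'}(p)=0$. By Step 2, $v'$ is spacelike. If $G(p)=0$, then $Q$ would be positive definite on $\Pi_H\oplus\mathbb Rv'=\{\varphi(p)=0\}$. But on this hyperplane $Q=\tau_1^2+\tau_2^2+cf^2$, with $c\le0$. This proves the claim.

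Also $\langle G(\pm T,0),k_\pm\rangle=\beta c-\alpha H>0$.

Orient $\Pi_H$ continuously, so that $(x,\tau_1)$ are oriented coordinates for large $\sigma$. Put $\Theta=\Theta_-+\Theta_0+\Theta_+$, where:

- $\Theta_-\in(-\frac\pi2,\frac\pi2)$ is the angle from $k_-$ to $G(-T,0)$;
- $\Theta_0$ is the total rotation of $G(s,0)$ for $-T\le s\le T$;
- $\Theta_+\in(-\frac\pi2,\frac\pi2)$ is the angle from $G(T,0)$ to $k_+$.

Then $\Theta$ is a continuous determination, on $(-\infty,E_*)$, of the angle from $k_-$ to $k_+$.

**Step 4: the two ends.** For large $\sigma$, the direction of $G(p)$ in the coordinates $(x,\tau_1)$ at $p$ is $(-1,0)+O(1/\sigma)$. By (8), $\Theta_\pm=-\pi/2+O(1/\sigma)$. By Lemma 2(a), transport by $t$ multiplies $x+i\tau_1$ by $e^{-i\sigma t}$, up to $O(1/\sigma)$. So $\Theta_0=2T\sigma+O(1/\sigma)$, and
$$\Theta=2T\sigma-\pi+O(1/\sigma). \tag{9}$$

As $H\uparrow E_*$, choose $v_H\in\Pi_H$ converging to a positive null vector of $\Pi_{E_*}$. By Step 2, $\langle G(s,0),v_H\rangle>0$ for all $s$ once $H$ is close to $E_*$. Then $|\Theta_0|<\pi$, and so $\Theta<2\pi$.

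Thus $\Theta$ takes each value $j\pi$, $j\ge2$, at some $H_j$. Since $Q(k_+)=Q(k_-)$, we have $k_+=(-1)^jk_-$ there. The asymptotic formula follows from (9). ∎

## 4. Reflection symmetry and a polynomial solution

Define
$$h(H)=H\prod_{j\ge2\text{ even}}\Big(1-\frac H{H_j}\Big),\qquad \eta(H)=\prod_{j\ge3\text{ odd}}\Big(1-\frac H{H_j}\Big).$$
We have $H_j=H_j^0+O(1)$, where $H_j^0=-(j+1)^2\pi^2/(8T^2)$. The product of $1-H/H_j^0$ over even $j\ge0$ is $\cos T\sigma$. Over odd $j\ge1$ it is $\sin(T\sigma)/(T\sigma)$.

On the circles $T|\sigma|=\pi(n+\frac14)$ we have $\sum_j|H-H_j^0|^{-1}\to0$ as $n\to\infty$. Comparing factors gives, on these circles,
$$|h|\asymp e^{T|\operatorname{Im}\sigma|},\qquad |\eta|\asymp|\sigma|^{-3}e^{T|\operatorname{Im}\sigma|}. \tag{10}$$
By (4) and Lemma 2(a), the components of $k_\pm$ on $s=0$ satisfy
$$f,\varphi=O(|\sigma|^3e^{T|\operatorname{Im}\sigma|}),\qquad \tau_1,\tau_2=O(|\sigma|^4e^{T|\operatorname{Im}\sigma|}). \tag{11}$$

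### The reflection

By Lemma 1 and Proposition 3, $m/h$ is entire. Apply (10), (11) and the maximum modulus principle on $s=0$. The first two components of $m/h$ vanish there, and the other two are independent of $H$.

The $\theta$-equations in (3) now give $\tau_2=0$, then $(\tau_1)_\theta=0$, and then $\omega_s\tau_1=0$. Since $m\not\equiv0$, we may multiply $h$ by a nonzero real constant to obtain
$$m=h(H)\,(0,0,1,0)\quad\text{and}\quad\omega_s=0\qquad\text{on } s=0. \tag{12}$$

Hence $\omega$ is even in $s$. By the fundamental theorem of surfaces, $s\mapsto-s$ is induced by an ambient isometry. Along $s=0$ this isometry fixes $X,e_2,N$ and reverses $e_1$. So it is a reflection in a totally geodesic plane. The waist $s=0$ lies in this plane and has curvature $e^{-2\omega}$.

The symmetry exchanges $k_\pm$, and also $w_\pm$. By (7), $u\circ X$ is even in $s$. So the radial field $\nabla u$ is tangent to the plane along the waist, and the plane contains the centre of $B$.

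### The polynomial solution

Let $k=(k_++k_-)/2$. By (12), $Q(m)=h^2$, and therefore
$$Q(k)=-(H^2-c)\Phi,\qquad \Phi:=D+(H^2-c)h^2 . \tag{13}$$
On $s=0$, symmetry gives $\tau_1(k)=0$. Writing $\tau=\tau_2$, the remaining components solve
$$f_\theta=e^\omega\tau,\qquad\varphi_\theta=-e^{-\omega}\tau,\qquad \tau_\theta=H(e^\omega\varphi-e^{-\omega}f)-ce^\omega f+e^{-\omega}\varphi. \tag{14}$$

By Proposition 3, (10) and (11), $k/\eta$ is a polynomial in $H$ of degree at most $3$ on $s=0$. Remove the common zeros of its components, which do not depend on $\theta$. This gives
$$k=\eta\,q\,\xi .$$
Here $q$ is a real polynomial. The factor $\xi$ is a periodic solution of (14), is nonzero for every $H\in\mathbb C$, and is a real polynomial in $H$ of some degree $d\le3-\deg q$.

The top coefficients of $\xi$ satisfy $e^\omega\varphi_d=e^{-\omega}f_d$. The first two equations of (14) then show that, after normalization,
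$$(f_d,\varphi_d,\tau_d)=(e^\omega,e^{-\omega},\omega_\theta). \tag{15}$$

By Lemma 1, $\eta q\ne0$ at the roots of $H^2-c$, and
$$H^2-c\ \text{ divides }\ \tau(\xi). \tag{16}$$
By (13) and (15), there is a real polynomial $R=2H^{2d-1}+\cdots$ with
$$Q(\xi)=-(H^2-c)R,\qquad \Phi=\eta^2q^2R. \tag{17}$$
In particular $1\le d\le3$. At $H^2=c$ we have $\Phi=(\alpha-\beta H)^2\neq0$, so $R\ne0$ there.

## 5. Floquet theory of the waist

Put $(\lambda_1,\lambda_2)=(2H,0)$ if $c=0$, and $\lambda_{1,2}=H\pm\sqrt{H^2+1}$ if $c=-1$. On the waist consider
$$(\psi_1)_\theta=\tfrac12(\lambda_1e^\omega+e^{-\omega})\psi_2,\qquad (\psi_2)_\theta=-\tfrac12(\lambda_2e^\omega+e^{-\omega})\psi_1. \tag{18}$$
Let $M(H)$ be the monodromy and $\Delta=\frac12\operatorname{tr}M$. Exchanging $\lambda_1$ and $\lambda_2$ conjugates the system, so $\Delta$ is entire in $H$. A diagonal rescaling shows that it has order at most $1/2$. We say that the *spectral genus* is $g$ if $\Delta^2-1$ has exactly $2g+1$ zeros of odd order.

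The usual theory of Hill's equation [MW] applies to (18), for three reasons.

- We have $\partial_\theta\operatorname{Im}(\psi_1\bar\psi_2)=\frac12e^\omega(\operatorname{Im}\lambda_1|\psi_2|^2+\operatorname{Im}\lambda_2|\psi_1|^2)$. For nonreal $H$ this has nonzero integral on any nonzero solution. So $\Delta\in[-1,1]$ only for real $H$.
- For real $H$ write $\psi=|\psi|(\sin\chi,\cos\chi)$. Then
$$2\chi_\theta=e^{-\omega}+e^\omega(\lambda_1\cos^2\chi+\lambda_2\sin^2\chi).$$
The right side is nondecreasing in $H$. It is positive at $\chi=0$ if $c=-1$, and at $\chi=\pi/2$ if $c=0$. So the rotation number $\rho(H)=\lim_n\chi(nP)/(n\pi)$ is continuous, nondecreasing and nonnegative.
- For real $H$, $M^{-1}\partial_HM$ is $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ times a positive definite matrix. So a zero of $\Delta^2-1$ is simple if $M\ne\pm I$. If $M=\pm I$ it is double, with $|\Delta|<1$ on both sides.

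Thus the zeros of $\Delta^2-1$ are the finite endpoints of the intervals $\{\rho=n\}$, $n=0,1,\dots$, and $\Delta=(-1)^n$ there. They are simple unless the interval is a point.

**Lemma 4.** *The zeros of $R$ are simple, and they are exactly the simple zeros of $\Delta^2-1$.*

*Proof.* For $H^2\ne c$, the formulas
$$f=S_{11}+S_{22},\qquad\varphi=\lambda_2S_{11}+\lambda_1S_{22},\qquad\tau=(\lambda_1-\lambda_2)S_{12} \tag{19}$$
identify (14) with the linear equation satisfied by the symmetric matrices $S=\psi\psi^{\mathsf T}$. Under this identification, $Q=-4(H^2-c)\det S$.

So $\xi$ gives a matrix $S\neq0$ with $MSM^{\mathsf T}=S$ and $\det S=R/4$. Then $M$ commutes with the nonzero traceless matrix $SJ$. Hence $M-\Delta I=\mu SJ$ with $\mu$ locally holomorphic, and
$$1-\Delta^2=\mu^2R/4. \tag{20}$$
At a double zero we have $M=\pm I$, so $\mu=0$ and $R\neq0$. At a simple zero, $R$ must vanish simply. This proves the lemma for $H^2\ne c$.

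At $H^2=c$ we have $R\ne0$, and $\Delta^2-1$ has no simple zero. Indeed, either $H$ is nonreal, or $c=H=0$. In the second case $M$ is rotation by half the total curvature of a closed plane curve, so $M=\pm I$. ∎

The spectral genus is therefore $d-1\le2$. **This completes the proof of Theorem A.**

## 6. Proof of Theorem B

Assume that the waist is simple.

**Step 1: $M(0)=-I$ and $\rho(0)=1$.** If $c=0$, then $2\chi$ increases over a period by the total curvature, which is $2\pi$.

If $c=-1$, then (19) at $H=0$ reads $(f,\varphi,\tau)=|\psi|^2(1,\cos2\chi,\sin2\chi)$. Let $b$ be a Busemann function of the hyperbolic plane containing the waist. The Hessian of $e^b$ is $e^b$ times the metric. So $e^b(1,\langle\nabla b,N\rangle,\langle\nabla b,e_2\rangle)$ solves (14), and we can choose $b$ to match the initial data of $\psi$.

Thus $|\psi|$ is periodic. Since $\nabla b$ never vanishes, Hopf's Umlaufsatz shows that $2\chi$ changes by $\pm2\pi$ over a period. The sign is $+$, because $\chi_\theta>0$ wherever $\cos2\chi=0$.

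**Step 2: a sum rule.** By Step 1, $\{\rho=1\}=\{0\}$. By (20), $|\Delta|\le1$ for large positive $H$. So the positive zeros of $\Delta^2-1$ come in pairs
$$0<E_2^-\le E_2^+<E_3^-\le E_3^+<\cdots,$$
and there is at most one negative zero $E_0$. Since $R$ has odd degree, $E_0$ exists and is a zero of $R$.

The zeros of $\Delta-1$ are $E_0$ and the $E_n^\pm$ with $n$ even. Since $\Delta'(0)=0$, Hadamard's factorization shows that their reciprocals sum to zero. Hence
$$\frac1{E_0}+\frac1{E_n^-}+\frac1{E_n^+}\le\frac1{E_0}+\frac1{E_2^-}+\frac1{E_2^+}\le0\qquad(n\ge2). \tag{21}$$

**Step 3: $d\le2$.** All $H_j$ are negative and $c\le0$. So $(H^2-c)h^2$ has nonnegative Taylor coefficients, and (13) gives $\Phi'''>0$ on $(0,\infty)$. Thus $\Phi$ has at most three positive zeros, counted with multiplicity. Since $\Phi(0)>0$ and $\Phi(+\infty)=+\infty$, it has at most two.

By Step 2, $R$ has $2d-2$ positive zeros. So (17) gives $d\le2$.

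If $d=1$, then (15) and (16) give $\omega_\theta=0$ on the waist. Whenever this holds, the Cauchy data of $\omega$ are independent of $\theta$. Then so is $\omega$, the waist is a circle, and the annulus is rotational.

From now on, $d=2$ and $\omega(0,\cdot)$ is nonconstant.

**Step 4: $\beta<0$.** The zeros of $R$ are $E_0$ and one pair $E_n^\pm$. By (21),
$$R'(0)/R(0)\ge0. \tag{22}$$
The real polynomial $q$ has degree at most one. By Step 3 it has no zero in $[0,\infty)$, so $q'(0)/q(0)\ge0$. Also $\eta(0)=1$ and $\eta'(0)>0$. Since $h(0)=0$, equations (13) and (17) give
$$-\frac{2\alpha\beta}{D(0)}=\frac{\Phi'(0)}{\Phi(0)}=2\eta'(0)+2\frac{q'(0)}{q(0)}+\frac{R'(0)}{R(0)}>0.$$
So $\beta<0$, which is statement 1. In particular, this case cannot occur for a free boundary annulus.

**Step 5: spherical curvature lines.** By (15) and (16), $\tau(\xi)=(H^2-c)\omega_\theta$. Integrating (14) gives
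$$\xi=(H^2-c)(e^\omega,e^{-\omega},\omega_\theta)+(f_*(H),\varphi_*(H),0). \tag{23}$$
Constancy of $Q(\xi)$ at $H=1$ then gives, on the waist,
$$\omega_\theta^2=-ce^{2\omega}-e^{-2\omega}-2a_1e^\omega+2b_1e^{-\omega}+\gamma \tag{24}$$
for real constants $a_1,b_1,\gamma$.

Following Wente [W], let $a(s),b(s)$ solve
$$a''=-(\gamma+8ab)a-2cb,\qquad b''=-(\gamma+8ab)b-2a, \tag{25}$$
with $a(0)=b(0)=0$, $a'(0)=a_1$ and $b'(0)=b_1$. Define functions of $(s,\omega)$ by
$$U=ae^\omega+be^{-\omega},$$
$$F=-(a^2+c)e^{2\omega}-(1+b^2)e^{-2\omega}-2a'e^\omega+2b'e^{-\omega}+\gamma+6ab.$$
Comparing powers of $e^\omega$ verifies the identities
$$F_s+UF_\omega=2U_\omega F,\qquad U_s+UU_\omega+\tfrac12F_\omega=e^{-2\omega}-ce^{2\omega}.$$

Solve $\tilde\omega_s=U(s,\tilde\omega)$ with $\tilde\omega(0,\cdot)=\omega(0,\cdot)$. By the first identity, $\tilde\omega_\theta^2$ and $F(s,\tilde\omega)$ satisfy the same linear equation in $s$. So they agree, by (24). By the second identity, $\tilde\omega$ solves the Gauss equation. It has the same Cauchy data as $\omega$, so near $s=0$
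$$\omega_s=a(s)e^\omega+b(s)e^{-\omega}. \tag{26}$$

By analyticity, on every line $s=\text{const}$ there is a nontrivial relation $c_0\omega_s=c_1e^\omega+c_2e^{-\omega}$. The vector $c_1X-c_0e_1-c_2N$, taken in $\mathbb R^3$ or in the hyperboloid model, is then constant along the line. So the line lies on a totally umbilic surface. This is statement 2.

**Step 6: symmetry.** By (24), $\omega(0,\cdot)$ is even about each critical point, and has exactly two critical points in each minimal period $P/n$. The four vertex theorem, which holds in both planes, gives $n\ge2$. By Cauchy uniqueness these symmetries extend to $\omega$, and hence are induced by ambient isometries. Together with $s\mapsto-s$ they generate $D_n\times\mathbb Z_2$. ∎

## 7. Proof of Theorem C

Let $c=0$, and put the centre of $B$ at the origin. A rotational annulus with simple waist is an embedded piece of a catenoid. So assume that the waist is simple and the annulus is not rotational.

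For $c=0$, all solutions of (25) exist on $\mathbb R$. This is stated in [FHM, §2.1], where the unknowns are $2a$ and $2b$. Hence (26) holds on all of $\Sigma$. Since $\omega_{\theta s}=U_\omega\omega_\theta$, the function $\omega(s,\cdot)$ is never constant. So $a(T)=\alpha$ and $b(T)=\beta$.

**Signs.** Substituting (23) into (14) and using (24) gives $\varphi_*=-a_1H$ and $f_*=b_1H-a_1$. Therefore
$$R=a_1^2-2a_1b_1H+O(H^2).$$
Since $R(0)\neq0$ we have $a_1\ne0$, and (22) gives $b_1/a_1\le0$.

Let $z$ be the height above the symmetry plane, with $\nabla z=e_z=e_1$ along the waist. Write $N_z=\langle N,e_z\rangle$. Put
$$W=a'b-ab'=2\int_0^sa^2,\qquad Z=-2\int_0^sab .$$
Using (25), (26) and $\omega_\theta^2=F$, direct substitution shows that
$$\big(ae^\omega+Z,\ \ ae^{-\omega}+W,\ \ a^2e^\omega+a'-abe^{-\omega},\ \ a\omega_\theta\big) \tag{27}$$
solves (3) at $H=0$. Comparing values at $s=0$, it equals
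$$a_1\big(z,\ N_z,\ \langle e_1,e_z\rangle,\ \langle e_2,e_z\rangle\big).$$

Suppose $a(s_0)=0$ for some $s_0\in(0,T]$. Then the harmonic function $z$ is constant on both $s=0$ and $s=s_0$, so it is linear in $s$. But $z_s=e^\omega$ is nonconstant on the waist, a contradiction. As $a(T)=\alpha>0$, it follows that $a>0$ on $(0,T]$ and $a_1>0$. So the waist satisfies (1).

Next, $(b/a)'=-W/a^2<0$, and $b/a\to b_1/a_1\le0$ as $s\downarrow0$. Hence $b<0$ and $Z>0$ on $(0,T]$. By (27),
$$z>0\quad\text{and}\quad N_z>0\qquad\text{for } 0<s\le T.$$

**Embeddedness.** On $s=T$ we have $X=(e_1+\beta N)/\alpha$. Since $z>0$ and $\beta<0$, this gives $\langle e_1,e_z\rangle>0$. Therefore
$$|\langle X\times e_2,e_z\rangle|=\big(N_z-\beta\langle e_1,e_z\rangle\big)/\alpha>0.$$
So the horizontal projection of this boundary curve has strictly monotone polar angle. Its winding number about the origin then equals its turning number. The projections of the lines $s=\text{const}$ give a regular homotopy to the waist, so this number is $\pm1$. Thus the projected curve is simple and has the same orientation as the waist.

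For $s>0$ the horizontal projection has a nonzero Jacobian of constant sign. The number of preimages of a point off the two curves is the absolute difference of their winding numbers, which is at most $1$. The projection is an open map, so it is injective on $0<s<T$.

The two halves of the annulus lie on opposite sides of the plane, and the interior lies in the open ball. Hence $X$ is an embedding.

**Injectivity of the correspondence.** The waist determines $\omega$, $a$, $b$ and the immersion. It remains to see that it determines $T$. The line at parameter $s$ lies on a sphere with centre $C(s)=X-(e_1+bN)/a$. Differentiating and using (27) gives
$$C'(s)=a_1a^{-2}e_z. \tag{28}$$
Let $(0,L)$ be the maximal interval on which $a>0$. Then $T$ is the unique point of $(0,L)$ at which $C$ lies in the symmetry plane.

**Surjectivity.** Given a curve as in Theorem C, construct $\omega$ by (25) and (26). Where $a\neq0$, the inequality $F=\omega_\theta^2\ge0$ bounds $|\omega|$. So $\omega$ exists for $|s|<L$. It defines a reflection-symmetric minimal annulus with the given waist, and (27) and (28) hold.

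Since $N_z\le1$, (27) gives $2\int_0^La^2\le a_1$. Hence $\int a^{-2}$ diverges at $L$: by Cauchy–Schwarz if $L=\infty$, and because $a(L)=0$ otherwise. It also diverges at $0$.

By (28), $C(T)$ lies in the symmetry plane for some $T\in(0,L)$. The curves $s=\pm T$ then lie on one sphere and meet it at the same constant angle. By the maximum principle, the piece $|s|\le T$ lies in the corresponding ball. After translation and rescaling it is a capillary minimal annulus in the unit ball. Its waist is simple, so it is embedded. ∎

**Remark.** The hypothesis $c\le0$ is used in Proposition 3 and in §§5–6, and no claim is made about $\mathbb S^3$. We also do not determine whether immersed examples of spectral genus two exist.
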